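\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\inte{\operatorname{int}}
\newtheorem{la}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{prop}{Proposition}
\begin{document}
\title[Completely invariant domains]{Entire functions with several completely invariant domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $q\in\{2,3,\dots,\infty\}$ we construct a transcendental entire function whose Fatou set has exactly $q$ components, each of them a completely invariant attracting basin. This settles a problem which goes back to Baker. We also construct an entire function with a completely invariant domain whose closure misses the projection of a logarithmic singularity. This disproves the conjecture of Bergweiler and Eremenko that a completely invariant domain contains all locally omitted values.
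\end{abstract}
\maketitle

\section{Introduction and results}

Let $f$ be a transcendental entire function. We are concerned with its {\em completely invariant domains}, that is, with the components $U$ of the Fatou set which satisfy $f^{-1}(U)=U$; see~\cite{Be93} for background. There are two classical questions about them: how many can there be, and which singular values must they contain?

Baker stated that there is at most one such domain~\cite{Ba70} and that it contains every critical value~\cite{Ba75}. Eremenko and Lyubich~\cite[Lemma~11]{EL92} applied his argument to the projections of logarithmic singularities of~$f^{-1}$. For indirect singularities there is a counterexample due to Bergweiler~\cite{Be02}. By a different method, Bergweiler and Eremenko~\cite[Theorem~1]{BE} proved that a simply connected domain with connected preimage contains the omitted value of $f$, if there is one. In particular this holds for a completely invariant domain. They conjectured that both statements remain true for {\em locally omitted values}, which are the projections of direct singularities of~$f^{-1}$.

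In 2016 Duval found a gap in Baker's argument, and Rempe-Gillen and Sixsmith~\cite{RS} showed that it cannot be repaired. For $e^z+z$ they found infinitely many disjoint simply connected domains with connected preimages. Another of their examples refutes the first, topological, part of the conjecture in~\cite{BE}. These examples do not produce invariant domains, and the dynamical questions remained open; see~\cite{Er,RS}. Uniqueness of the completely invariant domain is known under additional hypotheses, for instance if $f$ has finitely many singular values, if it omits a value, or if $\infty$ is accessible from the domain~\cite{RS}.

We show that in general there is no restriction on the number.

\begin{theorem}\label{t1}
Let $q\in\{2,3,\dots\}\cup\{\infty\}$. There exists a transcendental entire function whose Fatou set has exactly $q$ components. Each of them is a completely invariant attracting basin and contains a critical value.
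\end{theorem}

Thus both statements of Baker are false, and so is the consequence that a non-empty Fatou set has one or infinitely many components. A rational function, in contrast, has at most two completely invariant domains. Since the boundary of a completely invariant domain is the Julia set, the case $q\geq3$ gives the following.

\begin{cor}
The Julia set of an entire function, together with $\infty$, can be a Lakes of Wada continuum.
\end{cor}

Wandering domains forming Lakes of Wada were constructed by Mart\'\i-Pete, Rempe and Waterman~\cite{MRW}. They asked whether every component of $\C\setminus\overline U$ must meet the Julia set when $U$ is an invariant Fatou component. Theorem~\ref{t1} shows that the answer is negative.

Our second result disproves the dynamical part of the conjecture in~\cite{BE}, already for logarithmic singularities.

\begin{theorem}\label{t2}
There exist a transcendental entire function $f$ with a completely invariant attracting basin $U$ and a point $b\notin\overline U$ such that $f^{-1}$ has a logarithmic singularity over~$b$.
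\end{theorem}

Our method gives no control of the growth. We do not know whether there are such examples of finite order, or with a bounded set of singular values.

The functions are limits of maps between bounded domains. At each stage every basin reaches the boundary through a logarithmic tract, and along this tract it can be enlarged by a small perturbation. To join a component of the preimage to a basin, we attach new sheets to the Riemann surface, transfer the component to one of them, and move these sheets along the surface. The tracts obstruct this motion. The main step, Lemma~\ref{pass}, shows that a tract can be closed and reopened on the other side of an escaping singular value. It is proved by induction on the time of escape.

The idea of spending new branch points to connect old preimages is taken from~\cite{RS}. Successive approximation was introduced into this subject in~\cite{EL87}. Attaching sheets along a slit is classical~\cite{Ne}; for its use in dynamics see~\cite{PT}. Our systems of cuts resemble the spiders of~\cite{HS}.

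Section~2 sets up the notation and Section~3 describes the perturbations. Section~4 contains the inductive argument. Theorems~\ref{t1} and~\ref{t2} are proved in Sections~5 and~6.

\section{Preliminaries}

We write $B(a,r)=\{z:|z-a|<r\}$. By a {\em disc} we mean the closure of a Jordan domain. Throughout, $\Delta=B(0,R)$, $G$ is a Jordan domain with $\overline G\subset\Delta$, and $g:G\to\Delta$ is holomorphic. We assume that $g$ extends continuously to $\partial G$, with values in $\partial\Delta$, except at finitely many points, called {\em ends}. Near an end $\zeta$ we require that
\begin{equation}\label{end}
g=\mu\circ\exp\circ\,\psi .
\end{equation}
Here $\mu$ maps $B(0,1)$ conformally onto $\Delta$, and $\psi$ maps a neighborhood of $\zeta$ in $G$ conformally onto a neighborhood of $\infty$ in the left half-plane, with $\psi(\zeta)=\infty$. Thus $g$ uniformizes a simply connected Riemann surface spread over $\Delta$ with finitely many algebraic and logarithmic branch points. The critical values and the asymptotic values $\mu(0)$ are the {\em singular values} of~$g$.

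A {\em leg} $p$ is a set $L_p$ consisting of a disc $T_p\subset\Delta$, the {\em head}, and an arc from $\partial T_p$ to $\partial\Delta$ which otherwise lies in $\Delta\setminus T_p$, the {\em tail}. The leg is {\em outer} if $L_p\cap\overline G=\emptyset$. It is {\em inner} if $T_p\subset G$, the tail meets $\partial G$ only at an end $\zeta_p$, and
$$g(L_p\cap G)\subset\inte T_{\pi(p)}$$
for some leg $\pi(p)$. We then denote by $V_p$ the component of $g^{-1}(\inte T_{\pi(p)})$ containing $L_p\cap G$. An inner leg with $\pi(p)=p$ is {\em attracting}. A {\em configuration} is a map $g$ with finitely many disjoint legs, each inner or outer.

The tails divide $\partial\Delta$ into {\em sectors} and give the legs a cyclic order. The words ``precede'' and ``follow'' refer to the counterclockwise direction. The inner legs have the same cyclic order as their ends. They divide $\overline\Delta\setminus G$ into {\em rooms}. An outer leg does not disconnect its room.

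Suppose now that the configuration is {\em complete}, meaning that all singular values are interior points of heads. The set $\Omega=\overline\Delta\setminus\bigcup L_p$ is simply connected, and the components of $g^{-1}(\Omega)$ are the {\em sheets}. Crossing the tail of $p$ counterclockwise induces a permutation $\sigma_p$ of the sheets. These permutations generate a transitive group. Join each sheet by an edge to each cycle of each $\sigma_p$ which contains it. As $G$ is simply connected, the resulting graph has no closed paths, and we call it {\em the tree}. In particular, a cycle of one permutation has at most one sheet in common with an orbit of a group generated by some of the others.

If at most one end has its asymptotic value in $T_r$, then the cycles of $\sigma_r$, including the fixed points, correspond to the components of $g^{-1}(T_r)$. If there is such an end, then exactly one cycle $(s_j)_{j\in\Z}$, $s_{j+1}=\sigma_r(s_j)$, is infinite. By~\eqref{end}, all but finitely many $s_j$ are fixed by the other permutations, and as $j\to+\infty$ the $s_j$ approach the end counterclockwise. If the end is $\zeta_p$, so that $r=\pi(p)$, we denote this cycle by~$C_p$.

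We use the standard rules for changing a system of cuts. Redrawing one leg in the complement of the others does not change the permutations, provided that its head contains the same singular values and its tail ends in the same sector. If $x$ immediately precedes $p$ and the two legs are merged, the new permutation is $\sigma_p\sigma_x$. Finally, suppose that the tail of $p$ is replaced by a new one, so that the legs between the two tails, which preceded $p$, now follow it. We say that these legs {\em pass}~$p$. Label the sheets over a point outside the region between the two tails. Then for each passing leg $t$ we have the Hurwitz move
\begin{equation}\label{hurwitz}
\sigma_t\mapsto\sigma_p\sigma_t\sigma_p^{-1},
\end{equation}
so that each cycle $C$ of $\sigma_t$ is replaced by $\sigma_p(C)$. Nothing else changes. For a pass in the opposite direction, $\sigma_p$ is replaced by its inverse. An outer leg can always pass a neighbor, since the tail of the neighbor has to be changed only outside~$\overline G$.

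\section{Small modifications}

A procedure leading from $g:G\to\Delta$ to $g':G'\to\Delta'$ is a {\em small modification} if $G'\supset G$ and if, for any compact $K\subset G$ and any $\varepsilon>0$, it can be carried out so that $|g'-g|<\varepsilon$ on~$K$. A finite succession of small modifications is small, even if the number of steps is not known in advance, since we may allow the error $2^{-n}\varepsilon$ in the $n$-th step.

\begin{la}\label{conv}
Let $z_0\in G$, let $Z\subset\partial G$ be finite, and let $X_n\subset\overline G$ be closed sets shrinking to~$Z$. Let $\Phi_n:\overline G\setminus X_n\to\overline G$ be continuous, injective and holomorphic in the interior, with $\Phi_n(\partial G\setminus X_n)\subset\partial G$, $\Phi_n(z_0)=z_0$ and $\Phi_n'(z_0)>0$. Then $\Phi_n$ tends to the identity locally uniformly on $\overline G\setminus Z$.
\end{la}

{\em Proof.} We may assume that $G=B(0,1)$ and $z_0=0$. By reflection, the $\Phi_n$ extend to univalent maps of domains which exhaust the complement of $Z$ in the sphere. They fix $0$ and $\infty$ and map a given point of the unit circle into this circle. So they form a normal family whose limits are univalent outside~$Z$. Every limit is therefore a M\"obius transformation, and the normalization makes it the identity.\qed
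\medskip

There are three basic operations.

{\em Attaching.} Let $\eta\in\partial G$ lie in a sheet $s$. Cut $G$ along a short arc $\gamma$ from a point $y\in G$ to~$\eta$. To each bank glue an infinite chain of copies of $\overline\Delta$ cut along $g(\gamma)$. This creates a logarithmic branch point over $g(y)$. We enclose $g(y)$ in the head of a small new outer leg. Its permutation has one non-trivial cycle, consisting of $s$ and the new sheets. The other permutations fix the new sheets.

{\em Closing an end.} In the coordinate $\psi$ of~\eqref{end}, remove the set where $|\im\psi|>\pi M$, with a large integer~$M$. Identify the rays $\im\psi=\pm\pi M$ by translation and fill in the puncture. The branch point becomes algebraic, of local degree $M$, and only remote sheets are deleted.

In both cases the new surface is simply connected. We map it conformally onto $G$, normalized as in Lemma~\ref{conv}, and obtain $g':G\to\Delta$. Outside a small neighborhood of one boundary point we have $g'\circ\Phi=g$, with $\Phi$ as in that lemma. So these modifications are small.

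{\em Adding a tube.} Let $D\subset\Delta\setminus\overline G$ be a disc, joined to $\eta\in\partial G$ by an arc outside~$\overline G$. Let $G'$ be a Jordan domain consisting of $G$, a fixed small neighborhood of $D$, and a thin tube along the arc. Put $g'=g\circ\Phi$, where $\Phi:G'\to G$ is conformal. The Riemann surface does not change. By Lemma~\ref{conv}, as the tube gets thinner, $\Phi$ tends to the identity on $\overline G\setminus\{\eta\}$, and hence $\Phi(G'\setminus G)$ shrinks to~$\eta$.

If $\eta$ is not an end, then $g'(D)$ shrinks to $g(\eta)\in\partial\Delta$. If $\eta$ is an end, we compose $\Phi$ with a small hyperbolic rotation about $z_0$ so that a given point of $D$ is mapped to the curve where $\psi<0$. By Hurwitz's theorem, $g'$ then tends to $\mu(0)$ on~$D$. Thus $D$ lies as deep in the logarithmic tract as we please.
\medskip

In each operation we keep the heads, since the conditions $g(T_p)\subset\inte T_{\pi(p)}$ are open. The parts of the tails in $G$ are carried along by $\Phi^{\pm1}$, and are reconnected to the heads and to the outer parts by small adjustments. This does not affect the permutations.

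We combine the basic operations as follows.

{\em Absorbing.} An outer leg $x$ can be merged with a neighbor $p$, in such a way that the new head contains $T_x\cup T_p$ and the new leg lies in a thin neighborhood of the two legs and the sector between them. This is clear if $p$ is outer. If $p$ is inner, add a tube from $\zeta_p$ to $T_x$ along the two tails. Then $T_x\subset V_p$. Join the two heads by an arc in $V_p$, thicken the union to a disc in $V_p$, and draw a tail through the end. The leg $p$ remains inner, with the same $\pi(p)$.

{\em Opening.} Let $\eta\in\partial G$ be the endpoint of the lift of the tail of $r$ which lies between the sheets $s$ and $s'=\sigma_r(s)$. Attach at a point of $s$ next to $\eta$, and absorb the new leg into~$r$. The component of $g^{-1}(T_r)$ from which the lift starts acquires an end near~$\eta$. In $\sigma_r$ the step $s\mapsto s'$ is replaced by
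$$s\mapsto u_1\mapsto u_2\mapsto\cdots,\qquad\cdots\mapsto u_{-2}\mapsto u_{-1}\mapsto s',$$
with new sheets~$u_j$. If we close the new end at once, we have {\em inserted} finitely many new sheets into a cycle of $\sigma_r$, and a critical value into~$T_r$.

{\em Prolonging.} Let $r$ be outer and let $s$ be a sheet which meets $\partial G$ in the room of~$r$. Add a tube from a point of $s$ to~$T_r$. Enclose $g(T_r)$ in the head of a small new outer leg $r'$ near $\partial\Delta$. Open at the lift of the tail of $r'$ in $s$, and redraw the tail of $r$ through the new end, keeping its endpoint. Now $r$ is inner with $\pi(r)=r'$. The only non-trivial cycle of $\sigma_{r'}$ is $C_r$, which consists of $s$ and new sheets.

\begin{la}\label{relay}
Suppose that the configuration is complete, that every end belongs to an inner leg, and that $\pi$ is injective. Let $p$ be inner, $C_p=(s_j)$ and $n\in\Z$. There is a small modification with the following effect.

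First, the branches of the tree attached to $C_p$ at the sheets $s_j$ with $j\geq n$ are moved to the sheets $s_{j-M}$, for some large~$M$. Then the inner legs $t$ for which $C_t$ lies in these branches pass $p$, possibly together with some outer legs.
\end{la}

We call the first part a {\em shift}. It conjugates all permutations other than $\sigma_{\pi(p)}$ by one and the same permutation of the set~$C_p$.
\medskip

{\em Proof.} Open at the lift between $s_{n-1}$ and~$s_n$. Now $V_p$ has a second end~$\eta$. Draw a new tail from $T_p$ through $V_p$ to $\eta$, and on through the room of $\eta$ to $\partial\Delta$. Close the old end~$\zeta_p$. With respect to the old tail, $C_p$ has become
$$\dots,u_{-2},u_{-1},s_n,\dots,s_N,s_{-N'},\dots,s_{n-1},u_1,u_2,\dots$$
with large $N$ and~$N'$. Renumbering this cycle so that $s_{n-1}$ keeps its name gives the shift. Now replace the old tail by the new one. The inner legs between them are those whose ends lie on the counterclockwise arc from $\eta$ to~$\zeta_p$. These are the ends in the branches at $s_n,s_{n+1},\dots$.\qed
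\medskip

The next lemma enlarges the domain. It is a relative of Hilbert's lemniscate theorem. Similar interpolations between proper maps and powers are used in~\cite{BEL,BL}.

\begin{la}\label{extend}
Let $R_0<R$ and suppose that the outer legs do not meet $\overline{B(0,R_0)}$. There is a small modification $g':G'\to\Delta'$, with $G'\supset B(0,R_0)$ and $\Delta'\supset B(0,2R)$, which has the following properties.

For some $\Delta_2=B(0,R_2)\subset\Delta$ containing $\overline{G'}$, the heads and the singular values of $g$, the part of the new surface over $\Delta_2$ consists of the part of the old surface over $\Delta_2$ and finitely many univalent copies of~$\Delta_2$. There are no new ends. The legs persist, with the same heads and with tails continued outside~$\Delta_2$. The new singular values lie in the head of one new outer leg, which ends in a prescribed sector.
\end{la}

In particular, the old permutations are unchanged on the old sheets and fix the new ones.
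\medskip

{\em Proof.} If an end belongs to no leg, join it to $\partial\Delta$ by an auxiliary arc, to be treated like a tail. Choose a Jordan domain $G'\supset\overline G\cup\overline{B(0,R_0)}$ whose closure lies in $\Delta$ and avoids the outer legs, and whose boundary meets each inner tail in exactly one point~$\xi$. Let $\delta>0$ be small.

For each end in turn, add a tube in $G'$ along the tail with its tip at $\xi$, normalize so that the end moves to $\xi$, and close this end. Let $y$ be the resulting critical point. We keep the notation $g:G\to\Delta$. Now $g$ is proper, say of degree~$d$. The horizontal rays in the coordinate $\psi$ show that each $\xi$ has a neighborhood $W_\xi$ with the following property: every point of $G\cap W_\xi$ is joined to $y$ by an arc in $B(\xi,\delta)$ which $g$ maps injectively onto a hyperbolic geodesic segment of~$\Delta$. By Lemma~\ref{conv}, this property survives the treatment of the other ends.

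For $R_1$ close to $R$, the set $\Gamma=\{|g|=R_1\}$ is an analytic Jordan curve. Let $\varphi$ map the ring between $\Gamma$ and $\partial G'$ conformally onto $\{1<|w|<\rho\}$, with $|\varphi|=1$ on~$\Gamma$. We claim that, for $R_1$ close enough to $R$, each $W_\xi$ contains a closed radial line $\arg\varphi=\mathrm{const}$.

Indeed, as $R_1\to R$, the curve $\Gamma$ approaches~$\xi$. So $\rho\to1$, and some point of the curve $|\varphi|=\sqrt\rho$ tends to~$\xi$. By Koebe's theorem, the arc of this curve which is centered at that point and has angular length $\frac12\log\rho$ shrinks to~$\xi$. The radial lines through this arc form a family of modulus~$\frac12$. The modulus of the family of all curves joining the arc to the complement of a fixed neighborhood of $\xi$ tends to~$0$. This proves the claim.

Choose $R_2<R_1<R_3$ so close together that in $A=\{R_2\leq|g|\leq R_3\}$ the function $\varphi$ is defined and univalent and $a=d\log g/d\log\varphi$ has positive real part. In $A$ we have $g=\varphi^de^u$ with $u$ holomorphic. Let $\chi_1$ and $\chi_2$ be smooth monotone functions of $|g|$ with values in $[0,1]$, equal to $1$ near $\Gamma$, such that $\chi_1=0$ near $|g|=R_3$ and $\chi_2=0$ near $|g|=R_2$. Put
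$$F=\varphi^d e^{\chi_1u}\left(\chi_1+\chi_2\varphi^N\right)\quad\text{in }A.$$
Put $F=g$ inside $A$, and $F=\varphi^{N+d}$ in the rest of~$G'$.

Let $N\to\infty$. Where $\chi_2<1$, the function $\log F-\log g$ tends to $0$ in~$C^1$. Where $\chi_1<1$, the function $\log F-(N+d)\log\varphi$ is bounded in~$C^1$. In these regions $F$ is therefore locally injective, and its dilatation tends to~$0$. In the rest of $A$ we have $F=g\cdot(1+\varphi^N)$. At a critical point there, $\varphi^N=-a/(N+a)$, so that $|F|>R_2$ for large~$N$. After composition with a quasiconformal self-map of $G'$, which tends to the identity, $F$ becomes a proper holomorphic map of $G'$ onto $\Delta'=B(0,\rho^{N+d})$. Its new critical values lie outside~$\overline{\Delta_2}$.

It remains to restore the ends. For large $N$, each $W_\xi$ contains a radial line from $|g|=R_2$ to $\partial G'$ on which $\varphi^N>0$. Along it $|F|$ increases strictly. Join its initial point to $y$ by an arc as above. The image of this arc lies in $\overline{\Delta_2}$, which is hyperbolically convex. We obtain a slit in $B(\xi,2\delta)$ from $y$ to $\partial G'$ on which $F$ is injective. To its banks we glue two infinite chains of copies of $\overline{\Delta'}$, cut along the image of the slit. Over $\Delta_2$ this undoes the closing.

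Map the resulting surface conformally onto $G'$ to obtain~$g'$. By Lemma~\ref{conv}, applied to $G'$, the error is as small as we please if $\delta$ was chosen small enough. The inner tails, carried along through these steps, lead to the restored ends and stay in thin neighborhoods of the original tails. Finally, draw a leg outside $\overline{\Delta_2}$ whose head contains the new critical values, and continue the old tails around it.\qed

\section{Results needed for the proof of Theorem 1}

Consider a complete configuration with at least one attracting leg, in which every end belongs to an inner leg. Suppose that the legs carry a linear order $<$, unrelated to the cyclic one. Let $e_0$ be the smallest leg which is not attracting. Let $H_t$ be the group generated by the $\sigma_s$ with $s<t$, and let $O_t$ be the set of sheets moved by~$H_t$. We call the configuration {\em ordered} if the following conditions hold.

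\begin{itemize}
\item[(O1)] The attracting legs are the smallest and the outer legs are the largest. The map $\pi$ is strictly increasing, and $\pi(r)>r$ for every inner leg $r\geq e_0$.
\item[(O2)] For every $t>e_0$, the set $O_t$ is a single orbit of~$H_t$.
\end{itemize}

Let $r\geq e_0$ be inner and $t=\pi(r)$. Then $C_r$ meets~$O_t$. Otherwise $C_r$ would be a second non-trivial orbit of the group generated by $H_t$ and $\sigma_t$, contrary to (O2) or to transitivity. By the property of the tree, $C_r\cap O_t$ is a single sheet. We call it the {\em foot} of~$C_r$.

If a leg passes a smaller one, then by~\eqref{hurwitz} none of the groups $H_t$ changes. A shift along $C_p$ conjugates $H_t$ if $t\leq\pi(p)$, and preserves the orbits of $H_t$ if $t>\pi(p)$. So both operations preserve~(O2).

In the next two lemmas the configuration is ordered and one sheet is marked.

\begin{la}\label{pass}
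Let $r\geq e_0$, and let $p$ be the first leg following $r$ which is smaller than~$r$. There is a small modification after which

{\rm(a)} the cyclic order of the legs $\leq r$ has changed only in that $r$ has passed~$p$;

{\rm(b)} $\sigma_s$ is unchanged for $s<r$, and $\sigma_r$ is replaced by $\sigma_p\sigma_r\sigma_p^{-1}$.

\noindent It is composed of passes of legs $\geq r$ across smaller legs, and of shifts which fix the marked sheet and do not change $\sigma_s$ for $s\leq r$.
\end{la}

{\em Proof.} We use downward induction on~$r$. If $r$ is outer, then so are the legs between $r$ and $p$, and all of them can pass~$p$.

Let $r$ be inner and put $t=\pi(r)>r$. Remove from $\Delta$ thin neighborhoods of the legs $\geq t$, leaving a Jordan domain~$\Delta^*$. The orbit $O_t$ corresponds to a component $G^*$ of $g^{-1}(\Delta^*)$. By (O1), the ends on $\partial G^*$ are exactly the $\zeta_s$ with $s<r$. The legs smaller than $t$ divide $\partial\Delta^*$ into arcs. Apart from the ends, $\partial G^*$ consists of the lifts of these arcs to the sheets in $O_t$, and these lifts accumulate only at the ends. Their succession along $\partial G^*$ is determined by the permutations and the cyclic order of the legs smaller than~$t$.

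Take the arc of $\partial\Delta^*$ behind which $L_t$ lies, and let $\kappa$ be its lift to the foot of~$C_r$. The domain $V_r$ lies behind $\kappa$ and reaches $\partial G$ at~$\zeta_r$. Hence the first end which follows $\kappa$ on $\partial G^*$ is~$\zeta_p$.

Apply the induction hypothesis to~$t$. Then $t$ passes the next smaller leg $u$, the foot is replaced by its image under $\sigma_u$, and the succession of the lifts is unchanged. Thus $\kappa$ is replaced by the next lift. Repeating this, we make $\kappa$ approach~$\zeta_p$. Writing $C_p=(s_j)$, we conclude:
\begin{equation}\label{travel}
\text{\em eventually the foot of $C_r$ is a sheet $s_n$, and $n\to+\infty$.}
\end{equation}

We stop when all $s_j$ with $j\geq n$ are unmarked and are fixed by every $\sigma_u$ with $u<t$, $u\neq\pi(p)$. Now apply Lemma~\ref{relay}. The branches at these sheets contain~$C_r$. They meet $O_t$ only in the sheets $s_j$ themselves, so they contain no $C_s$ with $s<r$. Hence the shift does not change $\sigma_u$ for $u<t$, and the legs which pass $p$ are $r$ and possibly some larger ones.\qed

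\begin{la}\label{park}
Let $i$ be an attracting leg. Let $t_0\geq e_0$ and $t_{j+1}=\pi(t_j)$ for $j<m$, where $t_m$ is outer. By repeated application of Lemma~\ref{pass} to $t_0,\dots,t_m$ we can achieve the following. For every $j$, the first smaller leg following $t_j$ is~$i$. The feet of $C_{t_0},\dots,C_{t_{m-1}}$ are distinct unmarked sheets of~$C_i$.
\end{la}

{\em Proof.} Move $t_0$ until the first smaller leg following it is~$i$. Suppose that $t_j$ has been placed, and move $t_{j+1}$. By~\eqref{travel}, the foot of $C_{t_j}$ eventually lies in $C_i$, beyond the marked sheet and the previous feet, and stays there. Continue until the first smaller leg following $t_{j+1}$ is~$i$. By (a) and (b), what was achieved before is not disturbed.\qed

\section{Proof of Theorem 1}

An ordered configuration is {\em standard} if its non-attracting legs form one chain $e_0,\dots,e_k$, with $\pi(e_j)=e_{j+1}$ and $e_k$ outer, and if the following holds.

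\begin{itemize}
\item[(S)] For each attracting leg $i$, the only non-trivial cycle of $\sigma_i$ is~$C_i$. These cycles are disjoint. The permutation $\sigma_{e_0}$ has one non-trivial cycle, the {\em hub}, and it meets each of them.
\end{itemize}

\begin{la}\label{newbasin}
Standard configurations exist. A small modification adds to a standard configuration one more attracting leg, with a critical value in the interior of its head, and keeps it standard.
\end{la}

{\em Proof.} Insert new sheets into the hub, and let $s$ be one of them. Only $\sigma_{e_0}$ moves $s$, so $s\cap\partial G$ lies in one room. Attach at a point of $s$ over a sector of this room. The new end and the new outer leg $i$ are in the same room. Add a tube from this end to~$T_i$. Then $g(T_i)\subset\inte T_i$, and we redraw the tail of $i$ through the end. Insert sheets into $C_i$ to obtain a critical value, and make $i$ the smallest leg. Conditions (O1), (O2) and (S) hold.

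To obtain a first standard configuration, apply this procedure to $g(z)=2z$ on $B(0,1)$, with one outer leg $e_0$ and with the only sheet as the hub.\qed

\begin{prop}\label{connect}
Consider a standard configuration with at least two attracting legs. Let $i$ be one of them, and let $z\in G$ satisfy $g(z)\in\inte T_i$. Then a small modification gives a standard configuration in which $z\in V_i$.
\end{prop}

{\em Proof.} Suppose that $z\notin V_i$. By (S), the component of $g^{-1}(T_i)$ containing $z$ corresponds to a sheet $A$ fixed by~$\sigma_i$.
\smallskip

{\em Step 1. Preparing the tree.} Mark $A$, and apply Lemma~\ref{park} to $e_0,\dots,e_k$ and an attracting leg $i'\neq i$. The configuration remains standard, since $\sigma_{e_0}$ is only conjugated by permutations of attracting legs. We call the present legs and sheets {\em old}.

Put $m=k+2$ and $(r_1,\dots,r_m)=(i,e_0,\dots,e_k)$. Let $F_1$ be the common sheet of $C_i$ and the hub. For $1<j<m$ let $F_j$ be the foot of~$C_{r_j}$. The sheets $A,F_1,\dots,F_{m-1}$ are distinct.

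Two lifts of the tail of $r_{j+1}$ border on~$F_j$. Their endpoints bound a closed arc $I_j\subset\partial G$ which contains $\zeta_{r_j}$ and no other end. Indeed, in the tree the cycles of the attracting legs are attached to the hub, and all other infinite cycles are attached to~$C_{i'}$. So for $j=1$ we take the arc on the side of $F_1$, and for $j>1$ the arc on the side opposite to~$F_j$. The pairs of endpoints of these arcs are distinct and unlinked, no arc contains another, and none contains~$\zeta_{i'}$. Hence the $I_j$ are disjoint.

The two endpoints of $I_j$ lie in the two rooms adjacent to~$r_j$. Next to them, $F_j$ covers the two sectors adjacent to $r_{j+1}$, one at each endpoint.
\smallskip

{\em Step 2. A new singular value and its orbit.} Attach at a point of $A$ over the sector preceding~$i$. Let $v$ be the new asymptotic value and $D_1$ the head containing it. For the moment we discard its tail.

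Suppose that $j<m$ and that the disc $D_j$ lies in a room adjacent to~$r_j$. Add a tube to $D_j$ from a point of $F_j$ in this room, close to an endpoint of~$I_j$. Then $D_j\subset F_j$, and $g(D_j)$ lies in the interior of a small disc $D_{j+1}$ outside $\overline G$, next to the endpoint of the tail of~$r_{j+1}$. We end with a disc $D_m$ in the room of the outer leg~$r_m$.
\smallskip

{\em Step 3. Transferring $z$ to a new sheet.} We make $D_m,\dots,D_1$, in this order, the heads of legs $x_m,\dots,x_1$, where $x_j$ ends very close to~$r_j$. The leg $x_m$ is outer, and we may let it end on either side of~$r_m$.

Suppose that $x_{j+1}$ has been drawn. The lift of its tail to $F_j$ ends near an endpoint of~$I_j$. Open there. Draw the tail of $x_j$ from $D_j$ to the new end inside $g^{-1}(\inte T_{x_{j+1}})$. Continue it outside $G$, first alongside $I_j$ and then alongside the tail of~$r_j$. The compact sets $I_j\cup(L_{r_j}\setminus G)$ are disjoint, so the new tails can be kept disjoint. Now $x_j$ is inner, with $\pi(x_j)=x_{j+1}$, and $C_{x_j}$ consists of $F_j$ and new sheets.

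The two sides of $r_{j+1}$ lead to the two sides of~$r_j$. We choose the side for $x_m$ so that $x_1$ {\em follows}~$i$. Recall that the discarded tail preceded~$i$.

Let $\Omega_0$ be the complement of the old legs. The sheet $A$ and the sheets attached to it in Step~2 form a universal covering of $\Omega_0\setminus\{v\}$. Along its boundary, preimages of the old legs occur periodically. Those which bordered on $A$ fill one period, which begins with the preimage of $L_i$ containing~$z$. All the others are new and unbranched. The new tail of $x_1$ divides this boundary into periods which begin just after a preimage of~$L_i$. One of these contains all the old preimages except the first, and we give the corresponding sheet the name~$A$. Since the preimage containing $z$ is unbranched too, the old permutations are unchanged. But $z$ now corresponds to a new sheet $A'$ in the infinite cycle of~$\sigma_{x_1}$.

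Finally we draw a leg $x_0$ through the end created in Step~2, with a small head in the tract of this end. Then $\pi(x_0)=x_1$, the permutation $\sigma_{x_0}$ is the identity, and $A'\in C_{x_0}$.
\smallskip

{\em Step 4. Moving the new sheets.} Prolong the chain $e_0,\dots,e_k$ to $e_0,\dots,e_{k+m}$, always attaching the tube to an old sheet. Every room offers such a sheet: if we follow $\partial G$ from the end of a new cycle, we reach the old sheet of this cycle before meeting another end. Extend the order by
$$e_k<x_0<e_{k+1}<x_1<\dots<e_{k+m}<x_m .$$
The old permutations act transitively on the old sheets. Each new permutation has at most one non-trivial cycle, and this cycle contains an old sheet. So the configuration is ordered.

Mark $A'$, and apply Lemma~\ref{park} to $x_0,\dots,x_m$ and~$i$. The property $A'\in C_{x_0}\setminus O_{x_1}$ is preserved, since the shifts fix $A'$, and so do the permutations of the legs which $x_1$ passes. Also, $C_{x_j}$ remains the only non-trivial cycle of~$\sigma_{x_{j+1}}$.
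\smallskip

{\em Step 5. Merging.} The outer leg $x_m$ immediately precedes $i$, and we absorb it into~$i$. Suppose that $x_{j+1}$ has been merged with~$i$. As the foot of $C_{x_j}$ belongs to $C_i$, the head $T_{x_j}$ now lies in~$V_i$. Join it to $T_i$ by an arc in $V_i$ which avoids the tails, and close the end~$\zeta_{x_j}$. Redraw the tail of $x_j$ alongside this arc and $L_i$, so that it immediately precedes~$i$. By Lemma~\ref{park}, only larger legs pass $x_j$ in this process. Now merge $x_j$ with $i$: delete its tail, and replace $T_i$ by a disc in $V_i$ containing both heads and the arc. The leg $i$ remains attracting. We continue down to $j=0$.

The effect on $\sigma_i$ is that the cycles $C_{x_j}$, made finite by closing, are spliced into $C_i$ at their feet. Apart from the foot, the sheets of $C_{x_j}$ lay outside $O_{x_{j+1}}$, so (S) holds. Splicing in $C_{x_j}$ does not change the orbits of $H_t$ for $t>x_{j+1}$, and it adds these sheets to the orbit $O_t$ for $e_0<t<x_{j+1}$. So (O2) holds as well, and the configuration is standard. Since $A'\in C_i$, we have $z\in V_i$.\qed
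\medskip

The last lemma serves to exclude further Fatou components.

\begin{la}\label{dense}
Consider a standard configuration and a round disc $B=B(a,r)\subset G$. A small modification gives a standard configuration in which the orbit of some point of $B$ enters the interior of an attracting head.
\end{la}

{\em Proof.} Suppose that there is no such point yet, and let $X=\Delta\setminus\bigcup T_p$. The map $g:g^{-1}(X)\to X$ is a covering, and $g^{-1}(X)$ is relatively compact in~$X$. So $g$ expands the hyperbolic metric of $X$ uniformly. If all iterates were defined on $B$, they would map $B$ into $X$, since points of the non-attracting heads leave~$G$. This contradicts the Schwarz lemma. Hence some $g^n(B)$ contains a non-empty open set $B'\subset\Delta\setminus\overline G$.

We may assume that $B'\not\subset T_{e_k}$. To see this, choose non-empty finite sets $S_j\subset\inte T_{e_j}$ which contain the singular values in these heads and satisfy $g(S_j)\subset S_{j+1}$. Put $W_k=\inte T_{e_k}$, and let $W_j$ be the component of $g^{-1}(W_{j+1})$ containing~$T_{e_j}$. It is simply connected. Its points leave $G$ after exactly $k-j$ steps, so it meets no other leg and no other~$W_l$.

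Replace $T_{e_k}$ by a disc $T_k'\subset W_k$ with $S_k\subset\inte T_k'$ and $B'\not\subset T_k'$, and extend the tail. Suppose that $T'_{j+1}\subset W_{j+1}$ has been chosen. Its interior contains all singular values in $W_{j+1}$, so $W_j\cap g^{-1}(\inte T'_{j+1})$ is connected. In this set we draw a head $T_j'$ with $S_j\subset\inte T_j'$, and a tail up to~$\zeta_{e_j}$. This redrawing does not change the permutations.

Now take a small disc in $B'$ which avoids the legs, and make it the head of an outer leg. Its permutation is the identity. Let it pass other legs until it is a neighbor of an attracting leg, and absorb it.\qed
\medskip

{\em Proof of Theorem~\ref{t1}.} By Lemma~\ref{newbasin} we can start with a standard configuration with $q$ attracting legs, or with two if $q=\infty$. Let $(z_n,i_n)$ be a sequence in which every pair consisting of a rational point and one of the $q$ indices occurs infinitely often. Let $(B_n)$ be a sequence in which every round disc with rational center and radius occurs infinitely often. The $n$-th stage consists of four steps.

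\begin{itemize}
\item[(i)] If $q=\infty$, add an attracting leg.
\item[(ii)] If the leg $i_n$ is present, $z_n\in G$ and $g(z_n)\in\inte T_{i_n}$, apply Proposition~\ref{connect}. Choose an arc in $V_{i_n}$ from $z_n$ to~$T_{i_n}$.
\item[(iii)] If $B_n\subset G$, apply Lemma~\ref{dense}.
\item[(iv)] Prolong the outer leg so that the new outer leg lies in $\{|w|>R-1\}$. Apply Lemma~\ref{extend} with $R_0=R-1$, and merge the two outer legs.
\end{itemize}

The configuration remains standard in (iv), because (O2) and (S) do not involve the permutation of the new largest leg. We obtain maps $g_n:G_n\to\Delta_n$, where the $G_n$ increase to~$\C$. The attracting heads never decrease.

After each stage we have finitely many relations $g^l(Y)\subset\inte T$, with $Y$ compact and $T$ a present or former attracting head. They say that each such head is mapped into its own interior, that the arcs from (ii) are mapped into heads, and that the orbits from (iii) enter heads. These relations, and the presence of a critical value in each attracting head, persist for all functions close enough to $g_n$ on some compact subset of~$G_n$. As all modifications are small, we can make the $g_n$ converge locally uniformly to an entire function $f$ for which they all hold.

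The heads of the leg $i$ then lie in the immediate basin $U_i$ of an attracting fixed point of~$f$. These fixed points are distinct, since at every stage the heads are disjoint. Each $U_i$ contains a critical value.

Let $V$ be a component of $f^{-1}(U_i)$. By Iversen's theorem (see~\cite[Section~2]{BE}), $f(V)$ is dense in~$U_i$. So $V$ contains a rational point $z$ which $f$ maps into the interior of the first head of the leg~$i$. Step (ii) was then carried out for $(z,i)$ at some stage, and so $z$ is joined to $U_i$ by an arc in $f^{-1}(U_i)$. Hence $V=U_i$, and $U_i$ is completely invariant.

By (iii) and complete invariance, the union of the $U_i$ is dense in~$\C$. So there are no other Fatou components. For the same reason $f$ is not a polynomial of degree at least~$2$. Having two attracting fixed points, it is transcendental.\qed

\section{Proof of Theorem 2}

Here we need only Sections~2 and~3. We consider maps with two ends and a single leg $L$, which is attracting and has the head~$T$. All critical values lie in $\inte T$. The second end has the asymptotic value $b\in\Omega=\overline\Delta\setminus L$.

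One component $\Pi$ of $g^{-1}(\Omega)$ is a universal covering of $\Omega\setminus\{b\}$. The others are mapped homeomorphically onto $\Omega$, and we call them sheets. A sheet borders on only one component of $g^{-1}(T)$. As $G$ is connected, every component of $g^{-1}(T)$ therefore borders on~$\Pi$. We enumerate these components as $Q_n$, $n\in\Z$, in their order along $\partial\Pi$, with $T\subset Q_0$. A sheet is {\em good} if it borders on~$Q_0$.

We maintain the following condition.

\begin{itemize}
\item[(E)] There are discs $B_0=\overline{B(b,r)},B_1,\dots,B_k$ in $\Delta\setminus L$ such that $B_k\cap\overline G=\emptyset$ and, for $j<k$, the disc $B_j$ lies in a good sheet $F_j$ and $g(B_j)\subset\inte B_{j+1}$.
\end{itemize}

A point in a good sheet remains in a good sheet when the leg is enlarged or slightly moved, as long as the leg keeps away from $b$ and from the image of the point. To start, create an attracting leg for $g(z)=2z$ by attaching and adding a tube, as in Lemma~\ref{newbasin}. Then attach once more to obtain~$b$. Condition (E) holds with $k=0$.

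\begin{prop}\label{connect2}
Suppose that {\rm(E)} holds and that $g(z)\in\inte T$. A small modification gives a map of the same kind, satisfying {\rm(E)}, for which some iterate maps a path from $z$ to $T$ into $\inte T$.
\end{prop}

{\em Proof.} Let $z\in Q_n$. Attach at a boundary point of $\Pi$ which is not between $Q_0$ and $Q_n$, close the new end, and discard the new leg. Now $\Pi$ contains a critical point $y$ of local degree $M>|n|$, whose critical value $c$ is close to~$\partial\Delta$. There is only one room. So by adding tubes at $F_0,\dots,F_{k-1}$ in turn, we can achieve that $c_j=g^j(c)$ lies in $F_j$ for $j<k$, and that $c_k\in\Omega\setminus(\overline G\cup B_k)$.

Let $\phi_j:\Omega\to F_j$ be the inverse branches. Since $F_j\subset\Omega$, the composition $\phi=\phi_0\circ\dots\circ\phi_{k-1}$ embeds $\Omega$ in itself. It maps $c_k$ to $c$ and $g^k(b)$ to~$b$.

Let $\lambda_k$ be an arc in $\Omega\setminus B_k$ from $c_k$ to $\partial T$, which runs outside $\overline G$ until it comes close to the tail, and then alongside the tail. For $j<k$ let $\lambda_j$ be the arc $\phi_j(\lambda_{j+1})$, continued in $Q_0\cap\Omega$ up to~$\partial T$. This is possible because $F_j$ is good. Then $\lambda_0$ is a simple arc in $\Omega\setminus\{b\}$ from $c$ to $\partial T$, and
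\begin{equation}\label{arcs}
g(\lambda_j)\subset\lambda_{j+1}\cup T\quad\text{for }j<k.
\end{equation}

The $M$ lifts of $\lambda_0$ starting at $y$ divide $\Pi$ into $M$ parts. Only one part contains the logarithmic branch point, so the others are mapped univalently. Hence these lifts end on $M$ consecutive components~$Q_l$.

Choose a disc $D\subset\Delta\setminus(L\cup\overline G)$ containing $B_k$ and $c_k$ in its interior. A Dehn twist of $\lambda_k$ about $\partial D$ changes $\lambda_0$ by a Dehn twist about~$\phi(\partial D)$. This curve surrounds $b$ and $c$, so in $\Omega\setminus\{b,c\}$ it is parallel to the boundary. The twist therefore shifts the $M$ indices $l$ by one. So we can choose $\lambda_k$ such that both $0$ and $n$ are among them. Then there is a path $\gamma$ from $z$ to $T$ with $g(\gamma)\subset\lambda_0\cup T$.

Make a small disc around $c_k$ the head of an outer leg. Let its tail follow $\lambda_k$ until this arc comes close to the tail of $L$, and then run alongside $L$ to~$\partial\Delta$. Absorb this leg. The new head contains a path from $c_k$ to the old head which is homotopic to $\lambda_k$ in a thin neighborhood of $\lambda_k$ and the tail. We use this path in place of $\lambda_k$ and repeat the lifting with the new map. If the modification is small enough, the resulting paths are homotopic to the $\lambda_j$, and the lifts from the critical point end on the same components. By~\eqref{arcs}, an iterate maps the new path $\gamma$ into the interior of the new head.

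Finally we put $c$ into the head. The head contains $c_k$, and $c_{k-1}$ lay in a good sheet. So $c_{k-1}$ lies in the component of $g^{-1}(\inte T)$ containing $T$, and we enlarge $T$ along an arc in this component so that $c_{k-1}\in\inte T$. We treat $c_{k-2},\dots,c_0$ in the same way. These arcs avoid the discs $B_j$, so (E) is preserved.\qed
\medskip

{\em Proof of Theorem~\ref{t2}.} Let every rational point occur infinitely often in the sequence~$(z_n)$. At the $n$-th stage, apply Proposition~\ref{connect2} to $z_n$ if $z_n\in G$ and $g(z_n)\in\inte T$. Then add a tube from a good sheet to $B_k$, and enclose $g(B_k)$ in a small disc $B_{k+1}\subset\{|w|>R-1\}$. Apply Lemma~\ref{extend} with $R_0=R-1$, treating $B_{k+1}$ temporarily as the head of an outer leg. Absorb the leg containing the new critical values into~$L$. Then (E) holds with $k+1$ in place of~$k$.

As in Section~5, we make the maps $g_n$ converge to an entire function $f$ for which the heads lie in a completely invariant attracting basin~$U$. We also keep the relations $f(B_j)\subset\inte B_{j+1}$. Since $B_j\to\infty$, the disc $B_0$ does not meet~$U$. Thus $b\notin\overline U$.

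Fix a point $z_*$ in the logarithmic tract of the initial map over $B(b,r)$. If the modifications are small enough, then $z_*$ lies in the corresponding tract of every $g_n$, and moreover $0<|f(z_*)-b|<r$ and $f'(z_*)\neq0$. Let $H=\{w:\re w<\log r\}$. There are univalent maps $h_n:H\to\C$ and points $w_n\to w_*\in H$ such that
$$g_n(h_n(w))=b+e^w\quad\text{and}\quad h_n(w_n)=z_*.$$
The derivatives $h_n'(w_n)$ tend to $e^{w_*}/f'(z_*)\neq0$. By Koebe's theorem, a subsequence of $(h_n)$ converges to a univalent map $h$ with $f(h(w))=b+e^w$. Hence $f:h(H)\to B(b,r)\setminus\{b\}$ is a universal covering. So $f^{-1}$ has a logarithmic singularity over $b$, and in particular $f$ is transcendental.\qed

\end{document}
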